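\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\hh}{\mathfrak h}
\newcommand{\lsl}{\mathfrak{sl}}
\newcommand{\lso}{\mathfrak{so}}
\newcommand{\lsp}{\mathfrak{sp}}
\newcommand{\Spin}{\mathit{Spin}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Betti numbers of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57T15; secondary 53C20, 57S15}

\begin{abstract}
Let $M$ be a connected $n$-dimensional homogeneous space of a compact Lie group.
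We show that the $i$-th Betti number of $M$ with coefficients in any field is at
most $\binom ni$, and that the Betti numbers add up to $2^n$ only if $M$ is a torus.
This proves Gromov's Betti number conjecture for these spaces, without assumptions
on the fundamental group or on torsion. We deduce the same inequalities for closed
manifolds of cohomogeneity one, and Gromov's bound $2^n$ for non-negatively curved
closed manifolds of cohomogeneity two.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The real cohomology of a homogeneous space of a compact connected Lie group can be
computed from invariant differential forms. This goes back to a paper of
\'E.~Cartan from 1929 \cite{Cartan}. Since an invariant form is determined by its
value at one point, one obtains the following bound.

\begin{theorem}[\'E.~Cartan]\label{thm:Cartan}
If $M$ is a connected $n$-dimensional homogeneous space of a compact Lie group, then
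$\dim H^i(M;\R)\le\binom ni$ for all $i$.
\end{theorem}

Such a space carries a metric of non-negative sectional curvature. In 1981, Gromov
proved that the sum of the Betti numbers of a closed non-negatively curved manifold
is bounded in terms of the dimension alone, for coefficients in any field
\cite{Gromov}. He expected the torus to be extremal.

\begin{conjecture}[Gromov]\label{conj}
Let $M$ be a closed connected $n$-manifold of non-negative sectional curvature, and
let $\kk$ be a field. Then $\dim H^*(M;\kk)\le 2^n$.
\end{conjecture}

Gromov's constant was improved by Abresch \cite{Abresch}, whose bound is still much
larger than $2^n$. In characteristic $0$, the conjectured inequality holds for
homogeneous spaces by Theorem~\ref{thm:Cartan}, and for simply connected rationally
elliptic manifolds by work of Friedlander--Halperin \cite{FH}.

Neither argument applies in characteristic $p$. The cohomology of $G/H$ is then
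known to be a torsion product over $H^*(BG)$ if $G$ and $H$ are connected and have
no $p$-torsion, see Baum \cite{Baum}, Gugenheim--May \cite{GM} and Munkholm
\cite{Munkholm}. This leaves out the torsion primes of $G$ and $H$ as well as the
primes dividing the number of components of $H$. For instance, it does not cover
the quotient of $SU(N)$ by a non-trivial finite $p$-group. To our knowledge,
Conjecture~\ref{conj} has been open even for homogeneous spaces. We settle this case
by showing that Cartan's inequalities hold over every field.

\begin{theorem}\label{thm:main}
Let $M$ be a connected $n$-dimensional homogeneous space of a compact Lie group, and
let $\kk$ be a field. Then
\[
  \dim H^i(M;\kk)\le\binom ni \qquad\text{for all $i$.}
\]
In particular, $\dim H^*(M;\kk)\le 2^n$. Equality holds in this last inequality if
and only if $M$ is a torus.
\end{theorem}

Because no hypothesis is made on the isotropy group, the theorem applies to all
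orbits of a group action. This leads to further cases of the conjecture.

\begin{theorem}\label{thm:cohom}
Let a compact Lie group act smoothly on a closed connected $n$-manifold $M$, and let
$\kk$ be a field.
\begin{enumerate}
\item[(i)] If the action has cohomogeneity one, then $\dim H^i(M;\kk)\le\binom ni$
for all $i$.
\item[(ii)] If the action has cohomogeneity two and preserves a metric of
non-negative sectional curvature, then $\dim H^*(M;\kk)\le 2^n$.
\end{enumerate}
\end{theorem}

We do not prove Conjecture~\ref{conj} in general; see Remark~\ref{rem:limits} for
the limits of our method.

The proof of Theorem~\ref{thm:main} does not compute the cohomology. It starts from
Baum's idea of replacing the isotropy group by its maximal torus \cite{Baum}. In the
presence of torsion one has to extend this torus by a finite $p$-group and use the
transfer, as is customary for classifying spaces \cite{BG,JMO}. This gives the
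coefficientwise estimate
\begin{equation}\label{eq:intro}
  \sum_i\dim H^i(G/H;\F_p)\,t^i\preceq(1-t)^{-(r+s)}
\end{equation}
for every closed subgroup $H$, where $r$ is the rank of $G$ and $p^s$ the order of a
Sylow $p$-subgroup of the Weyl group (Proposition~\ref{prop:estimate}). Replacing
$H$ may increase the dimension of the space, but by Poincar\'e duality for $G/H$ we
need \eqref{eq:intro} only in degrees up to $n/2$. There it is good enough as soon as
$n\ge 2(r+s)-3$. For simple $G$ this threshold is linear in the rank, and few
subgroups have smaller codimension. We show in Section~\ref{sec:large} that the
corresponding homogeneous spaces fibre over Grassmannians or over a short list of
other spaces. An induction in Section~\ref{sec:homog} completes the proof, and
Theorem~\ref{thm:cohom} is derived in Section~\ref{sec:cohom}.

\section{Preliminaries}

\subsection{Notation}

Betti numbers depend only on the characteristic of the field, and for a closed
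manifold the rational ones are at most those modulo $p$. We therefore fix a prime
$p$ and take all cohomology with coefficients in $\F_p$. We write
\[
  b_i(X)=\dim H^i(X),\qquad P(X)=\sum_i b_i(X)\,t^i ,
\]
and $\preceq$ denotes the coefficientwise order on power series. Inequalities
between series with non-negative coefficients can be multiplied.

A closed connected $n$-manifold $M$ is called \emph{small} if
$P(M)\preceq(1+t)^n$, and \emph{strictly small} if in addition $b_1(M)<n$.

All Lie groups are compact, and all subgroups are closed. The identity component of
$H$ is $H^0$. We will use the classical fact that a compact Lie group acting almost
effectively on a connected $e$-manifold has dimension at most
\begin{equation}\label{eq:isom}
  e(e+1)/2 .
\end{equation}

\subsection{Poincar\'e series}

\begin{lemma}\label{lem:bundle}
Let $F\to E\to B$ be a fibre bundle of closed connected manifolds. Assume that
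$\pi_1(B)$ is a finite $p$-group or that $B$ is a torus. Then
\[
  P(E)\preceq P(B)\,P(F).
\]
Hence $E$ is small if $B$ and $F$ are so, and strictly small if moreover one of
them is strictly small.
\end{lemma}

\begin{proof}
In the first case the local system $H^j(F)$ has a filtration whose quotients are
trivial of rank one. Therefore $\dim H^i(B;H^j(F))\le b_i(B)\,b_j(F)$. For a torus
the same inequality follows from the existence of a cell structure with $b_i(B)$
cells of dimension $i$. Now apply the Serre spectral sequence.
\end{proof}

\begin{lemma}\label{lem:quotient}
If a group $Q$ of order $p^s$ acts freely on a closed manifold $X$, then
\[
  P(X/Q)\preceq P(X)\,(1-t)^{-s}.
\]
\end{lemma}

\begin{proof}
A composition series of $Q$ reduces the claim to $s=1$. The periodic resolution
shows that $\dim H^i(\Z/p;V)\le\dim V$ for any module $V$ and any $i$. The
Cartan--Leray spectral sequence then gives the result.
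\end{proof}

\begin{lemma}\label{lem:duality}
Let $M$ be a closed connected $n$-manifold whose fundamental group is a finite
$p$-group. Assume that
\begin{equation}\label{eq:criterion}
  P(M)\preceq(1-t)^{-m}\qquad\text{and}\qquad n\ge 2m-3
\end{equation}
for some integer $m\ge1$. Then $M$ is small, and it is strictly small if $n\ge4$.
\end{lemma}

\begin{proof}
For $i\le n/2$ we have $m+i-1\le\lceil n/2\rceil+\lfloor n/2\rfloor=n$, whence
\[
  b_i(M)\le\binom{m+i-1}{i}\le\binom ni .
\]
If $p$ is odd, then $M$ is orientable. So Poincar\'e duality holds for every $p$ and
covers the remaining degrees. If $n\ge4$, then $b_1(M)\le m\le(n+3)/2<n$.
\end{proof}

\subsection{Transfer}

\begin{lemma}\label{lem:transfer}
Let $L\subset H$ be subgroups of a connected group $G$. If the Euler characteristic
$\chi(H/L)$ is prime to $p$, then $P(G/H)\preceq P(G/L)$.
\end{lemma}

\begin{proof}
The map $G/L\to G/H$ is a smooth bundle with fibre $H/L$. Composing the induced map
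in cohomology with the Becker--Gottlieb transfer gives multiplication by $\chi(H/L)$
on $H^*(G/H)$, see \cite{BG}. Hence $H^*(G/H)$ injects into $H^*(G/L)$.
\end{proof}

In particular, we may take for $L$ the preimage of a Sylow $p$-subgroup of
$\pi_0(H)$. This does not change the dimension. To prove that $G/H$ is small or
strictly small, we may therefore assume that $\pi_0(H)$ is a $p$-group. If $G$ is
simply connected, this is the fundamental group of $G/H$.

\section{Normalizers of maximal tori}

\begin{proposition}\label{prop:estimate}
Let $G$ be a connected group of rank $r$ with Weyl group $W$, and let $p^s$ be the
largest power of $p$ dividing $|W|$. For any subgroup $H\subset G$ we have
\[
  P(G/H)\preceq(1-t)^{-(r+s)}.
\]
\end{proposition}

\begin{proof}
Let $S$ be a maximal torus of $H$, and let $L\subset N_H(S)$ be the preimage of a
Sylow $p$-subgroup of the finite group $N_H(S)/S$. The space
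$H/N_H(S)=H^0/N_{H^0}(S)$ has Euler characteristic $1$, and $H/L$ covers it with
degree prime to $p$. By Lemma~\ref{lem:transfer} it is enough to bound $P(G/L)$.

The group $L$ normalizes a maximal torus of $G$, compare \cite{BS,JMO}. We recall
the reason. The manifold $Y$ of maximal tori of $G$ has Euler characteristic $1$.
Since $S$ is a torus and $L/S$ a $p$-group,
\[
  \chi(Y^L)\equiv\chi(Y^S)=\chi(Y)=1\pmod p ,
\]
so that $Y^L$ is not empty.

Let $T$ be a maximal torus normalized by $L$. Then $Q=TL/T$ is a subgroup of $W$. It
is also a finite quotient of $L$, hence a $p$-group. Consider the bundle
\[
  T/(T\cap L)\longrightarrow G/L\longrightarrow G/TL=(G/T)/Q .
\]
Its fibre is a torus of dimension at most $r$. Its base has fundamental group $Q$
because $G/T$ is simply connected. Lemmas~\ref{lem:bundle} and~\ref{lem:quotient}
give
\begin{equation}\label{eq:GL}
  P(G/L)\preceq(1+t)^r\,P(G/T)\,(1-t)^{-s}.
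\end{equation}
The flag manifold $G/T$ has a decomposition into even-dimensional cells \cite{Bott}.
Its Poincar\'e polynomial is therefore the same as over the rationals,
\[
  P(G/T)=\prod_{j=1}^r\bigl(1+t^2+\dots+t^{2(d_j-1)}\bigr)\preceq(1-t^2)^{-r},
\]
where the $d_j$ are the degrees of $W$. Substituting this into \eqref{eq:GL} proves
the claim.
\end{proof}

Now let $G$ be simple and simply connected. Then $G$ is one of the groups
\begin{equation}\label{eq:list}
  SU(2),\quad SU(3),\quad SU(N)\ (N\ge5),\quad Sp(N)\ (N\ge3),\quad
  \Spin(N)\ (N\ge5),
\end{equation}
or it is exceptional. The Weyl groups of rank $r$ have the orders $(r+1)!$,
$2^r\,r!$ and $2^{r-1}\,r!$ in the classical cases and
\[
  2^2\cdot3,\qquad 2^7\cdot3^2,\qquad 2^7\cdot3^4\cdot5,\qquad
  2^{10}\cdot3^4\cdot5\cdot7,\qquad 2^{14}\cdot3^5\cdot5^2\cdot7
\]
in the exceptional ones. Thus $s$ never exceeds the $2$-adic valuation
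$v_2(|W|)$. We set
\[
  \ell(G)=2\bigl(r+v_2(|W|)\bigr)-3
\]
and call a subgroup $H\subset G$ \emph{large} if $0<\dim G/H<\ell(G)$.

\begin{corollary}\label{cor:notlarge}
Let $G$ be simple and simply connected, and let $H\ne G$ be a subgroup such that
$\pi_0(H)$ is a $p$-group. If $H$ is not large, then $G/H$ is strictly small.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:estimate} and Lemma~\ref{lem:duality}, $G/H$ is small, and
strictly so if its dimension $n$ is at least $4$. If $n\le3$, then $G=SU(2)$ and
$n\ge2$ by \eqref{eq:isom}. For $n=3$ the proposition gives $b_1\le2$. For $n=2$ we
have a surface with finite fundamental group, so that $b_1\le1$.
\end{proof}

\section{Large subgroups}\label{sec:large}

Since $v_2(k!)\le k-1$ for $k\ge1$, we have
\begin{equation}\label{eq:ell}
  \ell(SU(N))\le4N-7,\qquad \ell(Sp(N))\le6N-5,\qquad \ell(\Spin(N))\le3N-5 .
\end{equation}
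We also need the following exact values.
\[
\begin{array}{c|ccccccccc}
  G & SU(2) & SU(3) & SU(5) & Sp(3) & G_2 & F_4 & E_6 & E_7 & E_8\\ \hline
  \ell(G) & 1 & 3 & 11 & 11 & 5 & 19 & 23 & 31 & 41
\end{array}
\]
\[
\begin{array}{c|cccccccc}
  N & 5 & 6 & 7 & 8 & 9 & 10 & 11 & 12\\ \hline
  \ell(\Spin(N)) & 7 & 9 & 11 & 17 & 19 & 21 & 23 & 27
\end{array}
\]

\subsection{Irreducible Lie algebras}

A complex Lie subalgebra $\hh\subset\lsl_d$ acting irreducibly on $\C^d$ is
semisimple. We call it \emph{standard} if it is conjugate to $\lsl_d$, $\lso_d$ or
$\lsp_d$. The irreducible representations of simple Lie algebras $\hh$ of dimension
less than $\dim\hh$ are tabulated in \cite{AVE}. We use the following consequence of
that table. If $\hh\subset\lsl_d$ is simple, irreducible and not standard, then
$\dim\hh\le3d$. If moreover $d\le11$, then $\dim\hh\le d$ unless $(\hh,d)$ is one of
\begin{equation}\label{eq:AVE}
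  (\lsl_3,6),\quad(\lsl_4,10),\quad(\lsl_5,10),\quad(\mathfrak g_2,7),\quad(\lso_7,8).
\end{equation}
The first three of these representations are not self-dual, and the last two are
orthogonal.

\begin{lemma}\label{lem:irred}
Let $d\ge5$, and let $\hh\subset\lsl_d$ be irreducible and not standard. Assume that
$(\hh,d)$ is neither $(\mathfrak g_2,7)$ nor $(\lso_7,8)$.
\begin{enumerate}
\item[(i)] One has $\dim\hh\le d^2/4+2$.
\item[(ii)] If the representation is self-dual, then $\dim\hh\le d^2/4$. For
$d=5,6,7,8,9,10$ one then has $\dim\hh\le3,6,7,13,12,18$, respectively. For $d=8$ the
dimension is at most $9$ unless $\hh=\lsl_2\oplus\lsp_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
For simple $\hh$ this follows from the facts just quoted. Note that $3d\le d^2/4$
for $d\ge12$, that the first three pairs in \eqref{eq:AVE} satisfy
$\dim\hh\le d^2/4$, and that $\lsl_2$ is the only simple Lie algebra of dimension
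less than $8$.

Otherwise $\hh=\mathfrak a\oplus\mathfrak b$ acts on $\C^a\otimes\C^b$, where
$2\le a\le b$ and both factors are irreducible. Hence
$\dim\hh\le a^2+b^2-2\le d^2/4+2$. If the product is self-dual, then each factor is
orthogonal or symplectic. As $d\ge6$, this gives
\[
  \dim\hh\le\tfrac12a(a+1)+\tfrac12b(b+1)\le3+\tfrac18d(d+2)\le\tfrac14d^2 .
\]
The first of these bounds equals $13$, $12$ and $18$ for $d=8$, $9$ and $10$. For
$d=6$ we must have $\hh=\lsl_2\oplus\lso_3$. For $d=8$ we have $\mathfrak a=\lsl_2$,
and $\mathfrak b$ is one of $\lsl_2$, $\lso_4$ and $\lsp_4$.
\end{proof}

\subsection{Classification}

\begin{proposition}\label{prop:large}
Let $G$ be simple and simply connected, and let $H\subset G$ be large. Then there is
a connected subgroup $K\ne G$ that contains $H^0$ and is normalized by $H$, and such
that one of the following holds after applying an automorphism of $G$.
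\begin{enumerate}
\item $G/KH$ is the complex, quaternionic, real or oriented real Grassmannian of
$a$-planes in $(a+b)$-space, where $1\le a\le b$, and $a+b\ge5$ in the real cases.
\item $G/K$ is $Sp(4)/(Sp(2)\times Sp(2))$ or $SO(8)/(SO(4)\times SO(4))$.
\item $G/K$ is $SO(2a)/U(a)$ with $3\le a\le5$.
\item $G/K$ is $SU(6)/Sp(3)$, $\Spin(7)/G_2$ or $F_4/\Spin(9)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We write $n=\dim G/H$. By \eqref{eq:isom}, the groups $SU(2)$ and $SU(3)$ have no
large subgroups.

The maximal connected subgroups of the exceptional groups are known
\cite{BdS,Dynkin}. The smallest codimension of a proper subgroup of $G_2$, $F_4$,
$E_6$, $E_7$, $E_8$ is $6$, $16$, $26$, $54$, $112$, respectively, see also
\cite{Mann}. Hence only $F_4$ has large subgroups. Every proper connected subgroup
of $F_4$ not conjugate to $\Spin(9)$ has dimension at most $28$, that is,
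codimension at least $24$. So $K=H^0=\Spin(9)$ in this case.

It remains to consider the three series in \eqref{eq:list}. Let $V$ be the defining
representation, of dimension $N$ over the complex numbers, the quaternions or the
reals. If $V$ is reducible under $H$, then $H$ stabilizes a non-zero subspace of
dimension $a\le N/2$. Taking for $K$ the identity component of the stabilizer of
this subspace, we are in case~(1).

Assume from now on that $H$ acts irreducibly. Then $V$ is the sum of the
$H$-translates of an irreducible $H^0$-submodule. Hence $V$ is an orthogonal sum of
irreducible $H^0$-submodules of equal dimension. Let $j$ be their number.

\smallskip
\emph{The case $G=SU(N)$, $N\ge5$.}
If $j\ge2$, then $\dim H\le N^2/2-1$. If $j=1$, the same inequality holds unless
$H^0=Sp(N/2)$: it is clear for $\lso_N$ and for the pairs $(\mathfrak g_2,7)$ and
$(\lso_7,8)$, and otherwise it follows from Lemma~\ref{lem:irred}\,(i). But this
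inequality gives $n\ge N^2/2\ge\ell(G)$. So $N$ is even and $H^0=Sp(N/2)$. Now
$n=(N-2)(N+1)/2$ is at least $4N-7$ for $N\ge8$. Therefore $N=6$, and we take
$K=H^0$.

\smallskip
\emph{The case $G=Sp(N)$, $N\ge3$.}
Note that $N^2+N\ge\ell(G)$. Assume first that $j=1$. If $V=\C^{2N}$ is reducible as
a complex representation of $H^0$, then it is the sum of an $N$-dimensional complex
representation and its dual, whence $\dim H\le N^2$. If it is irreducible, the same
bound follows from Lemma~\ref{lem:irred}\,(ii). Thus $n\ge N^2+N$, and $H$ is not
large.

For $j\ge2$ we have $H^0\subset Sp(N/j)^j$ and so $n\ge2N^2(1-1/j)$. If $j\ge3$,
this is at least $4N^2/3\ge N^2+N$. If $j=2$, it equals $N^2$, which is at least
$6N-5$ for $N\ge5$. Therefore $j=2$ and $N=4$. Since $n<19$, the group $H^0$ has
codimension at most $2$ in $Sp(2)\times Sp(2)$. By \eqref{eq:isom} it contains both
factors, and we take $K=H^0$.

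\smallskip
\emph{The case $G=\Spin(N)$, $N\ge5$.}
We denote connected subgroups by their images in $SO(N)$. If $H^0=G_2\subset SO(7)$,
we are in case~(4). Suppose that $N=8$ and that $H^0$ is one of the irreducible
subgroups $\Spin(7)$ and $Sp(2)\cdot Sp(1)$. By triality, an automorphism of
$\Spin(8)$ takes $H^0$ to $SO(7)$ or to $SO(5)\times SO(3)$. The irreducible summands
of $V$ then have different dimensions. So the image of $H$ acts reducibly, and we
are in case~(1).

Otherwise one of the following holds.
\begin{enumerate}
\item[(a)] $j\ge2$, and $\dim H\le N(N/j-1)/2$.
\item[(b)] $j=1$, $N$ is even, and $H^0\subset U(N/2)$.
\item[(c)] $V\otimes\C$ is irreducible under $H^0$, and
Lemma~\ref{lem:irred}\,(ii) applies.
\end{enumerate}
In each case $\dim H\le N^2/4$, so that $n\ge N(N-2)/4$. This is at least $\ell(G)$
for $N=11$ and $N=12$ by the table, and for $N\ge13$ by \eqref{eq:ell}. For smaller
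$N$ we have the following bounds.
\[
\begin{array}{l|cccccc}
  N & 5 & 6 & 7 & 8 & 9 & 10\\ \hline
  \text{lower bound for $\dim H$ if $H$ is large} & 4 & 7 & 11 & 12 & 18 & 25\\
  \text{upper bound for $\dim H$ in (a)} & 0 & 6 & 0 & 12 & 9 & 20\\
  \text{upper bound for $\dim H$ in (b)} & & 9 & & 16 & & 25\\
  \text{upper bound for $\dim H$ in (c)} & 3 & 6 & 7 & 9 & 12 & 18
\end{array}
\]
Hence (c) does not occur, and (a) occurs only for $H^0=SO(4)\times SO(4)$, where we
take $K=H^0$. In case (b) we have $N=2a$ with $a=3$, $4$ or $5$, and $H^0$ has
codimension at most $2$, $4$ or $0$ in $U(a)$, respectively. By \eqref{eq:isom}, the
group $SU(a)$ acts trivially on $U(a)/H^0$. So $SU(a)$ is contained in $H^0$ and is
its commutator subgroup. Consequently, $H$ normalizes $SU(a)$ as well as the
centralizer of $SU(a)$ in $SO(2a)$, which is the centre of $U(a)$. We can thus take
$K=U(a)$.
\end{proof}

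\subsection{The base spaces}

\begin{lemma}\label{lem:base}
In the situation of Proposition~\ref{prop:large}, assume that $\pi_0(H)$ is a
$p$-group. Then $B=G/KH$ is strictly small, and $\pi_1(B)$ is a $p$-group.
\end{lemma}

\begin{proof}
The group $Q=\pi_1(B)=KH/K$ is a quotient of $\pi_0(H)$, hence a $p$-group. It is
also a subgroup of $N_G(K)/K$, and $B=(G/K)/Q$. Since $G\ne SU(2)$, we have
$\dim B\ge4$. It therefore suffices to find an $m$ satisfying \eqref{eq:criterion}
in each of the four cases. For the cohomology of the spaces $G/K$ we refer to
\cite{MT}.

(1) Let $\delta\in\{1,2,4\}$ be the real dimension of the ground field. The Schubert
cells of dimension $\delta i$ in the unoriented Grassmannian correspond to
partitions of $i$ into at most $a$ parts of size at most $b$. The generating
function of the cells is thus bounded by
\[
  \prod_{k=1}^a\bigl(1-t^{\delta k}\bigr)^{-1}\preceq(1-t)^{-a}.
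\]
We can take $m=a$ because $\delta ab\ge2a-3$. The oriented real Grassmannian is
connected and has twice as many cells in each dimension. For $i\ge1$ we have
$2\binom{a+i-1}{i}\le\binom{2a+i-1}{i}$, as one sees by counting monomials of degree
$i$ in two disjoint sets of $a$ variables. So we can take $m=2a$. Indeed,
$ab\ge4a-3$ follows from $a\le b$ and $a+b\ge5$.

(2) The normalizer of $K$ permutes the two irreducible summands of $V$. In the
symplectic case we get $|Q|\le2$, and we can take $m=3$ by (1) and
Lemma~\ref{lem:quotient}. In the orthogonal case $N_G(K)/K$ has order $4$. If
$|Q|\le2$, we take $m=8+1$. If $|Q|=4$, then $B$ is the quotient of the unoriented
Grassmannian by a free involution, and we take $m=4+1$. In all cases
$\dim B=16\ge2m-3$.

(3) We have $P(G/K)=\prod_{k=1}^{a-1}(1+t^{2k})\preceq(1-t)^{-(a-1)}$. The normalizer
of $U(a)$ preserves the complex structure up to sign, so that $|Q|\le2$. We can take
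$m=a$ because $a(a-1)\ge2a-3$.

(4) The Poincar\'e polynomials of the three spaces are
\[
  (1+t^5)(1+t^9),\qquad 1+t^7,\qquad 1+t^8+t^{16},
\]
and each is bounded by $(1-t)^{-1}$. In each case $N_G(K)$ is the product of $K$ and
the centre of $G$, so that $N_G(K)/K$ has order $3$, $2$ and $1$, respectively. We
can take $m=2$.
\end{proof}

\section{Homogeneous spaces}\label{sec:homog}

Theorem~\ref{thm:main} is a consequence of the following more precise statement.

\begin{theorem}\label{thm:small}
Let $M$ be a connected homogeneous space of a compact Lie group. Then $M$ is small.
It is strictly small unless it is a torus.
\end{theorem}

Here a point counts as a torus.

\begin{proof}
We use induction on $n=\dim M$, the case $n=0$ being clear. Let $n>0$, and write
$M=G/H$ with $G$ connected.

Assume first that $G$ is simple and simply connected. By Lemma~\ref{lem:transfer} we
may assume that $\pi_0(H)$ is a $p$-group. If $H$ is not large, then $M$ is strictly
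small by Corollary~\ref{cor:notlarge}. If $H$ is large, we choose $K$ as in
Proposition~\ref{prop:large} and consider the bundle
\[
  K/(K\cap H)\longrightarrow G/H\longrightarrow G/KH .
\]
The fibre is a connected homogeneous space of dimension less than $n$, hence small
by induction. So $M$ is strictly small by Lemmas~\ref{lem:base}
and~\ref{lem:bundle}.

Next let $G$ be simply connected, but not simple. We show that $M$ is strictly small
by a second induction, on the number of simple factors. We may again assume that
$\pi_0(H)$ is a $p$-group. Write $G=G'\times G''$ with $G'$ simple, and let $H'$ be
the projection of $H$ to $G'$. There is a bundle
\[
  G''/(G''\cap H)\longrightarrow G/H\longrightarrow G'/H' .
\]
The fundamental group $\pi_0(H')$ of the base is a quotient of $\pi_0(H)$. Both base
and fibre have dimension at most $n$ and are homogeneous under simply connected
groups with fewer factors. Each of them is therefore a point or strictly small.
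They are not both points, and Lemma~\ref{lem:bundle} applies.

In general, we may replace $G$ by a finite cover and assume that it is the product
of a torus and a simply connected group $G'$. The base of the bundle
\[
  G'/(G'\cap H)\longrightarrow G/H\longrightarrow G/G'H
\]
is a torus. If the fibre is a point, then $M$ is a torus. Otherwise the fibre is
strictly small by the previous steps, and so is $M$ by Lemma~\ref{lem:bundle}.
\end{proof}

We write $P_c$ for the Poincar\'e polynomial of cohomology with compact supports.

\begin{corollary}\label{cor:thom}
Let $E$ be a real vector bundle of rank $c$ over a connected $e$-dimensional
homogeneous space $O$ of a compact Lie group. Then $P_c(E)\preceq t^c(1+t)^e$.
\end{corollary}

\begin{proof}
If $p=2$ or if $E$ is orientable, this follows from the Thom isomorphism and
Theorem~\ref{thm:small}. Otherwise let $\tilde E$ be the pull-back of $E$ to its
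orientation double cover $\tilde O\to O$. The space $\tilde O$ is connected and
again homogeneous under a compact Lie group. As $p$ is odd, $H_c^*(E)$ injects into
$H_c^*(\tilde E)$.
\end{proof}

\section{Actions of low cohomogeneity}\label{sec:cohom}

In this section we prove Theorem~\ref{thm:cohom}. We may assume that the acting
group $G$ is connected. Let $\pi\colon M\to X=M/G$ be the quotient map. We refer to
\cite{Bredon} for slices and orbit types.

\subsection{Cohomogeneity one}

By Mostert's theorem \cite{Mostert}, either $X$ is a circle and $\pi$ a fibre bundle,
or $M$ is the union of closed tubular neighbourhoods of two orbits $O_-$ and $O_+$,
glued along their boundaries. In the first case $M$ is small by
Theorem~\ref{thm:small} and Lemma~\ref{lem:bundle}.

In the second case, let $c_\pm\ge1$ be the codimension of $O_\pm$. The complement of
$O_-$ is a vector bundle of rank $c_+$ over $O_+$. The long exact sequence for
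cohomology with compact supports and Corollary~\ref{cor:thom} give
\begin{align*}
  P(M)&\preceq(1+t)^{n-c_-}+t^{c_+}(1+t)^{n-c_+}\\
      &\preceq(1+t)^{n-1}+t\,(1+t)^{n-1}=(1+t)^n .
\end{align*}
This proves Theorem~\ref{thm:cohom}\,(i).

\subsection{Cohomogeneity two}

Assume that the action is isometric of cohomogeneity two and that $M$ has
non-negative curvature. For $x\in X$ let $V_x$ be the slice representation of the
isotropy group $G_x$ at a point above $x$. A small ball around $x$ is identified with
a ball in the cone $V_x/G_x$.

Representations of cohomogeneity two are polar. By a theorem of
Lytchak--Thorbergsson \cite{LT}, an orbit space is a Riemannian orbifold if all slice
representations are polar. Hence $X$ is a closed Riemannian $2$-orbifold, and it has
non-negative curvature by O'Neill's formula. Its strata are the regular part, the
mirrors (that is, the components of the boundary minus the corners), the corners and
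the cone points. They are the components of the orbit type strata, because the
Euclidean factor of $V_x/G_x$ is the space of fixed vectors. In particular, $\pi$ is
a fibre bundle over each stratum.

\begin{lemma}\label{lem:rays}
The preimage in $V_x$ of each of the following rays in $V_x/G_x$ is a linear
subspace:
\begin{enumerate}
\item[(a)] the ray perpendicular to the mirror if $x$ lies on a mirror,
\item[(b)] any ray if $x$ is a cone point of order $2$,
\item[(c)] either boundary ray if $x$ is a corner of order $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) the preimage is the orthogonal complement of the fixed line.

In case (b) the unit sphere of $V_x$ fibres over a circle, so that $\dim V_x=2$. The
group $G_x$ then acts through $\{\pm1\}$, and the preimage is a line.

In case (c) let $A$ and $A'$ be the orbits in the unit sphere above the two boundary
rays. They are a right angle apart, which means $\langle u,u'\rangle\le0$ for all
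$u\in A$ and $u'\in A'$. The average of $A'$ is a fixed vector, hence zero. It
follows that $A$ is orthogonal to $A'$. Every unit vector in the span of $A$ is thus
at a right angle from $A'$ and therefore belongs to $A$.
\end{proof}

By a \emph{piece} of $X$ we mean a subset of one of the following kinds:
\begin{itemize}
\item a point, or an open arc contained in a stratum;
\item a \emph{spoke} at $x$, that is, a half-open arc that starts at $x$ along a ray
as in Lemma~\ref{lem:rays} and is contained in a single stratum apart from $x$;
\item a \emph{star} of $x$, that is, an open neighbourhood of $x$ admitting a
stratum-preserving homeomorphism to $V_x/G_x$ that takes $x$ to the apex.
\end{itemize}

\begin{lemma}\label{lem:piece}
For any piece $Y$ we have $\dim H_c^*(\pi^{-1}(Y))\le2^{n-2}$.
\end{lemma}

\begin{proof}
All orbits have dimension at most $n-2$. For a point or an open arc, the claim
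therefore follows from Theorem~\ref{thm:small}.

A spoke or star $Y$ is an open cone over a compact space $Z$, and the sheaves
$R^i\pi_*\F_p$ are constant along its open rays. The complement of a smaller open
cone $Y'\subset Y$ is of the form $Z\times[0,1)$. It has no cohomology with compact
supports with coefficients in these sheaves. Hence
$H_c^*(\pi^{-1}(Y'))\to H_c^*(\pi^{-1}(Y))$ is an isomorphism. As the cones $Y'$ form
a neighbourhood basis of $x$ in $Y$, the group $H_c^*(\pi^{-1}(Y))$ is the inverse
limit of the corresponding groups over all open neighbourhoods of $x$ in $Y$. So we
may replace $Y$ by its intersection with a small metric ball. By the slice theorem
and Lemma~\ref{lem:rays}, $\pi^{-1}(Y)$ is then a vector bundle over the orbit
$\pi^{-1}(x)$. Now apply Corollary~\ref{cor:thom}.
\end{proof}

\begin{proposition}\label{prop:four}
The space $X$ is a disjoint union of pieces $Y_1,\dots,Y_k$ with $k\le4$ such that
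$Y_1\cup\dots\cup Y_i$ is closed for each $i$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the surface underlying $X$. Suppose that there are $c$ cone points,
of orders $m_i$, and $d$ corners, of orders $n_j$. The Gauss--Bonnet theorem gives
\[
  \chi(\Sigma)\ge\sum_{i=1}^c\Bigl(1-\frac1{m_i}\Bigr)
  +\frac12\sum_{j=1}^d\Bigl(1-\frac1{n_j}\Bigr)\ge\frac c2+\frac d4 .
\]
If the outer terms are equal, then all orders are $2$. This leaves the cases below.
In each of them we list at most three pieces whose union is closed and has a star as
its complement.

\emph{Torus or Klein bottle.} Here $c=d=0$. Take the vertex and the two open edges
of the standard cell structure.

\emph{Annulus or M\"obius band.} Again $c=d=0$. Let $C$ be one boundary circle of the
annulus or the core circle of the M\"obius band. Take a point $x_0\in C$, the open
arc $C\smallsetminus\{x_0\}$, and a spoke leading from a boundary point outside $C$
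to $x_0$.

\emph{Sphere.} Here $c\le4$. If $c\le3$, mark three points including all cone points.
Take two of them and an open arc between them that avoids the third. If $c=4$, take
one cone point $x_0$ and disjoint spokes leading from two others to $x_0$.

\emph{Projective plane.} Here $c\le2$. Mark two points including all cone points.
Take one of them and an open arc that completes it to an embedded non-contractible
loop avoiding the other.

\emph{Disc.} Here $2c+d\le4$. If $c=0$ and $d\le3$, mark three boundary points
including all corners. Take two of them and the open boundary arc between them that
avoids the third. If $d=4$, take one corner $x_0$ and the two spokes along the
boundary from the adjacent corners to $x_0$. If $c=1$, mark two boundary points
including all corners. Take one of them, the cone point, and an open arc between
these two. If $c=2$, take a boundary point $x_0$ and disjoint spokes from the two
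cone points to $x_0$.
\end{proof}

The long exact sequences for cohomology with compact supports, together with
Lemma~\ref{lem:piece} and Proposition~\ref{prop:four}, now give
\[
  \dim H^*(M)\le\sum_{i=1}^k\dim H_c^*\bigl(\pi^{-1}(Y_i)\bigr)\le4\cdot2^{n-2}=2^n .
\]
This proves Theorem~\ref{thm:cohom}\,(ii).

\section{Examples}

\subsection{Real flag manifolds}

Let $H\cong(\Z/2)^{N-1}$ be the group of diagonal matrices in $SO(N)$. The real flag
manifold $SO(N)/H$ has the rational cohomology of $SO(N)$, of total dimension
$2^{\lfloor N/2\rfloor}$. For $p=2$ its Poincar\'e polynomial is
\[
  \prod_{k=1}^{N-1}\bigl(1+t+\dots+t^k\bigr),
\]
so that the total dimension is $N!$. Thus the rational Betti numbers of a
homogeneous space can be far smaller than those modulo $p$.

\subsection{The quaternion group}

For $N=3$ the previous example is the quotient of $SU(2)$ by the quaternion group of
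order $8$. Its Poincar\'e polynomial $1+2t+2t^2+t^3$ attains the bound
$(1-t)^{-2}$ of Proposition~\ref{prop:estimate} up to the middle dimension. The
$k$-th power of this space has dimension $n=3k$ and total Betti number $6^{n/3}$. So
even for homogeneous spaces with finite fundamental group, the base $2$ in
Theorem~\ref{thm:main} cannot be replaced by a number less than
$6^{1/3}\approx1.817$.

\begin{remark}\label{rem:limits}
Surfaces of high genus with the trivial action show that the curvature assumption in
Theorem~\ref{thm:cohom}\,(ii) cannot be dropped. Our arguments do not cover arbitrary
biquotients or flat manifolds. For these spaces, the analogues of the projections in
Section~\ref{sec:homog} have singular fibres, and Lemma~\ref{lem:bundle} does not
apply.
\end{remark}

\end{document}
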